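\documentclass{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\hd}{\dim_{\mathrm H}}
\newcommand{\m}{\mathbf m}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Lip}{\operatorname{Lip}}

\title{Distance sets of conformally generated fractals:\\ intervals above dimension one half}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the distance set of the Julia set of a rational map contains an interval whenever the hyperbolic dimension exceeds $1/2$ and the Julia set does not lie in a circle. The same holds for limit sets of Schottky groups. The threshold is sharp, and is half of Falconer's threshold for general planar sets.
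\end{abstract}

\section{Introduction}

Fraser and Pollicott \cite{FP} proved that a conformally generated planar set of Hausdorff dimension greater than one determines a set of distances of Hausdorff dimension one. Their principal examples were Julia sets and limit sets of Schottky groups, and their hypothesis is the one suggested by Falconer's conjecture for arbitrary sets. In this article we find the threshold that these examples actually obey, which is $1/2$. Below it the distance set is null for trivial reasons. We prove that above it the distance set contains an interval, provided that the fractal does not lie in a circle. No genericity is assumed, and the result covers all rational maps, with hyperbolic dimension in place of Hausdorff dimension.

\subsection{Distance sets}

For $E\subset\C$ write $D(E)=\{|x-y|:x,y\in E\}$. The problem of relating the sizes of $E$ and $D(E)$ goes back to Falconer \cite{Falconer}. The results of \cite{FP} built on the work of Orponen \cite{Orponen} on self-similar sets and of Ferguson, Fraser and Sahlsten \cite{FFS} on CP-chains. Shmerkin and Wang \cite{SW} later treated all sets of equal Hausdorff and packing dimension, and a proof of Falconer's conjecture has recently been given by OpenAI \cite{OpenAI}; see also \cite{BIY,ILLLR}. In the plane, that theorem and the classical theorem on intervals read as follows.

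\begin{thm}[\cite{OpenAI}, \cite{MS}]
Let $E\subset\C$ be compact. If $\hd E>1$, then $D(E)$ has positive length. If $\hd E>3/2$, then $D(E)$ contains an interval.
\end{thm}

The first threshold cannot be lowered, even for self-similar sets. Indeed, let $E$ consist of the sums $\sum_n(9N^2)^{-n}a_n$ with $a_n\in\{0,\dots,N\}^2$. Then $\hd E\to1$ as $N\to\infty$, while $\hd D(E)\leq\hd(E-E)<1$ for $N\geq2$. Any result below dimension one must therefore exclude this kind of arithmetic structure. For us, nonlinearity will do so.

\subsection{Scenery, projections and sums}

After zooming in on two pieces of a conformal fractal, the distance function becomes a sum of two orthogonal projections. The dimensions of projections and sums are by now well understood \cite{HS,BJ,Pyorala}. Algom, Rodriguez Hertz and Wang \cite{ARW} have recently proved absolute continuity for projections of nonlinear self-conformal measures, and for convolutions of such measures on the line. Their method is to estimate Littlewood--Paley pieces in $L^1$; see also Jin and Sahlsten \cite{JS}. Our Proposition \ref{ac} is an adaptation of that method.

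Absolute continuity does not produce an interval. For sums of Cantor sets on the line, intervals were obtained by Moreira and Yoccoz \cite{MY} after a generic perturbation. We borrow their language of limit geometries and configurations, but we cannot perturb. The cancellation which replaces perturbation is related to Dolgopyat's method \cite{Dolgopyat} and to flattening arguments for measures which do not concentrate on hyperplanes \cite{BKS}.

\subsection{Our setting}

Let $U\subset\C$ be the open unit disc and $\mathcal I=\{0,1,\dots\}$ a finite alphabet with at least two letters. A \emph{conformal system} is a family of univalent maps $S_i:3U\to\frac12U$, $i\in\mathcal I$, such that the sets $S_i(\overline U)$ are pairwise disjoint. Write $F$ for its attractor, $o$ for the fixed point of $S_0$, and $S_u=S_{u_1}\circ\dots\circ S_{u_n}$ for a word $u$. On $2U$ we have $|S_i'|\leq1/2$, and the maps $S_u$ have bounded distortion.

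A \emph{past} is a left-infinite sequence $\omega=\dots\omega_{-2}\omega_{-1}$. Its \emph{limit geometry} is the univalent map
\[
h_\omega=\lim_{n\to\infty}\frac{S_{\omega_{-n}\dots\omega_{-1}}-S_{\omega_{-n}\dots\omega_{-1}}(o)}{S'_{\omega_{-n}\dots\omega_{-1}}(o)}
\]
on $3U$. These maps describe the scenery of $F$; compare \cite{BF,MY}. The convergence is exponentially fast on $2U$, so that $|h_\omega-h_{\omega'}|\leq C2^{-n}$ there if $\omega$ and $\omega'$ share their last $n$ letters. Moreover
\begin{equation}\label{renorm}
h_\omega\circ S_u=h_\omega(S_uo)+(h_\omega\circ S_u)'(o)\,h_{\omega u}.
\end{equation}

\begin{defn}
A conformal system is \emph{non-flat} if no set $h_\omega(F)$ lies in a line. It is \emph{faithful} if the map $\omega\mapsto h_\omega$ is injective.
\end{defn}

Faithfulness says that the shape of a small piece of $F$ remembers where the piece came from. It is a complex version of the separation condition for the dual system studied by B\'ar\'any, Kolossv\'ary and Troscheit \cite{BKT}.

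\section{Results}

\subsection{Smooth images of conformally generated fractals}

\begin{thm}\label{main}
Consider a non-flat and faithful conformal system with $\hd F>1/2$. Let $\Psi(x,y)$ be a real $C^2$ function on a neighbourhood $W$ of a point of $F\times F$ at which $\nabla_x\Psi\neq0$ and $\nabla_y\Psi\neq0$. Then $\Psi(W\cap(F\times F))$ contains an interval. In particular, $D(F)$ contains an interval.
\end{thm}

We will prove Theorem \ref{main} in Sections \ref{secconf}--\ref{secmain}. The idea is as follows. Zooming in turns $\Psi$ into a \emph{configuration}, that is, a linear function of two limit geometries. To each configuration we attach a measure on $F\times F$, and we show that its image has a H\"older density. A large high-frequency oscillation in this density would force the many cylinders along one level set to contribute in phase. Level sets meet $F\times F$ in sets which are not flat, so two slightly different configurations cannot both be in phase. By faithfulness, a configuration also determines the cylinder from which it arose. Thus an in-phase configuration has essentially one in-phase parent, whereas it needs many in-phase children. As we move up through the scales, in-phase configurations die out.

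\subsection{Geometric applications}

We count lines as circles. Schottky groups are classical: they are generated by reflections in, or pairings of, circles bounding disjoint closed discs. The hyperbolic dimension of a rational map is the supremum of the dimensions of its hyperbolic sets. It equals the dimension of the Julia set when the map is hyperbolic. The hypotheses of Theorem \ref{main} turn out to be automatic after approximating from within.

\begin{prop}\label{within}
Let $X$ be the Julia set of a rational map of degree at least two which is not postcritically finite, or the limit set of a Schottky group. Suppose that $X$ does not lie in a circle. Let $s>0$ be smaller than the hyperbolic dimension in the first case, and smaller than $\hd X$ in the second. Then $X$ contains a similar copy of the attractor $F$ of a non-flat and faithful conformal system with $\hd F>s$.
\end{prop}

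Our main result on distance sets is the following.

\begin{thm}\label{distance}
Let $X$ be the Julia set of a rational map of hyperbolic dimension greater than $1/2$, or the limit set of a Schottky group with $\hd X>1/2$. If $X$ does not lie in a circle, then $D(X\cap\C)$ contains an interval.
\end{thm}

We will prove Proposition \ref{within} and Theorem \ref{distance} in Section \ref{secappl}. The threshold is sharp. For hyperbolic Julia sets and Schottky limit sets the box and Hausdorff dimensions agree, so $\hd D(X\cap\C)\leq2\hd X$. For example, let $J_c$ be the Julia set of $z^2+c$, where $c$ is not real and lies outside the Mandelbrot set. The multipliers of the fixed points are not real, so $J_c$ does not lie in a circle. Hence $D(J_c)$ contains an interval if $\hd J_c>1/2$, and has dimension less than one if $\hd J_c<1/2$.

Theorem \ref{main} is local, so it also gives intervals in the restricted distance sets of \cite{FP}: one may allow only directions in a given open set, as long as this contains a direction determined by $F$. We make no claim at dimension exactly $1/2$. Nor do we treat sets lying in a circle, for which the question concerns differences of Cantor sets on the line.

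\section{Proofs}

\subsection{Configurations}\label{secconf}

Until Section \ref{secappl} the system is as in Theorem \ref{main}. After passing to an iterate we may assume that $\sum_i\inf_{2U}|S_i'|^s\geq1$ for some $s\in(1/2,1)$. There is then a Bernoulli measure $\mu$ on $F$, with positive weights, such that
\[
\mu(S_uF)\leq C|S_u'(o)|^s,\qquad \mu(B(x,r))\leq Cr^s.
\]
Random words are distributed according to $\mu$, and $\m=\mu\times\mu$. Constants depend only on the system and $\mu$, except as indicated by subscripts.

Fix $a\in(0,1)$ with $|(h_\omega\circ S_i)'(o)|\geq a$ for all $\omega$ and $i$. A \emph{configuration} is a function
\begin{equation}\label{conf}
\phi(x,y)=\Re\big(\lambda h_\omega(x)+\lambda'h_{\omega'}(y)\big),\qquad |\lambda|=1,\quad a/2\leq|\lambda'|\leq2/a.
\end{equation}
The set $\Theta$ of configurations is compact for the supremum norm $\|\cdot\|$ on $U\times U$. Let $C_0=\sup_\Theta\|\phi\|$. By faithfulness, $\lambda,\lambda',\omega,\omega'$ are continuous functions of $\phi$. Put $\mathbf h_\phi(x,y)=(\lambda h_\omega(x),\lambda'h_{\omega'}(y))$.

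For a pair of words $w=(u,v)$ let $S_w=S_u\times S_v$ and $z_w=S_w(o,o)$, and call $Q_w=S_w(F\times F)$ a cylinder. With $\rho_w(\phi)=|(h_\omega\circ S_u)'(o)|$, equation (\ref{renorm}) gives
\[
\phi\circ S_w=\phi(z_w)+\rho_w(\phi)\,\phi_w,
\]
where $\phi_w$ has the form (\ref{conf}), apart from the bounds on $|\lambda'|$, with pasts $\omega u$ and $\omega'v$. We call $w$ \emph{balanced} for $\phi$ if $\phi_w\in\Theta$. A level $t$ of $\phi$ corresponds to the level $t_w=(t-\phi(z_w))/\rho_w(\phi)$ of $\phi_w$.

For $2^{-n}<a/2$ let $\mathcal W_n(\phi)$ be the set of pairs $(u,v)$ in which $u$ and $v$ are minimal subject to
\[
|\lambda(h_\omega\circ S_u)'(o)|\leq2^{-n},\qquad|\lambda'(h_{\omega'}\circ S_v)'(o)|\leq2^{-n}.
\]
The corresponding cylinders form nested partitions of $F\times F$. For $w\in\mathcal W_n(\phi)$ we have $\rho_w\asymp2^{-n}$ and $\m(Q_w)\leq C2^{-2sn}$. The second coefficient of $\phi_w$ has modulus in $[a,1/a]$, so $w$ is balanced for every configuration in a neighbourhood of $\phi$ of fixed size.

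\begin{lma}\label{metric}
There are $C,\kappa\geq1$ with the following properties.
\begin{enumerate}
\item[(1)] If $k=\lambda h_\omega-\lambda'h_{\omega'}$ with $\lambda,\lambda'\in\C$, and $B\subset U$ is a disc of radius $r$, then $\sup_{2U}|k|\leq Cr^{-\kappa}\operatorname{osc}_B\Re k$.
\item[(2)] $\Theta$ is a doubling metric space.
\item[(3)] $\|\phi'-\phi\|\leq C\|\phi'-\sigma\phi\|$ for $\phi,\phi'\in\Theta$ and $\sigma\geq0$.
\item[(4)] If $w$ is balanced for $\phi$ and $\phi'$, then $|\rho_w(\phi')/\rho_w(\phi)-1|\leq C\|\phi-\phi'\|$ and
\[
C^{-1}\rho_w(\phi)^\kappa\|\phi-\phi'\|\leq\|\phi_w-\phi'_w\|\leq C\|\phi-\phi'\|.
\]
\end{enumerate}
\end{lma}

\begin{proof}
Let $\Xi=h_\omega'/h_{\omega'}'$. If $\omega\neq\omega'$ and $u$ is their longest common suffix, then $\Xi$ is a constant multiple of $\Xi_0\circ S_u$, where $\Xi_0$ is the same ratio for two pasts with different last letters. By faithfulness, the functions $\Xi_0$ form a compact family of non-constant holomorphic functions on $3U$. Hence
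\begin{equation}\label{poly}
|\Xi_0'|\asymp|P|\quad\text{on }2U
\end{equation}
for a monic polynomial $P$ of bounded degree with bounded roots. By bounded distortion, $\sup_{2U}|\Xi'|\leq Cr^{-\kappa}\sup_B|\Xi'|$, and this is trivial if $\omega=\omega'$. By Cauchy's estimate the same inequality, with larger $\kappa$, holds for $\lambda\Xi-\lambda'$, and so for $k'=(\lambda\Xi-\lambda')h'_{\omega'}$. Since $k(o)=0$, the Borel--Carath\'eodory inequality gives (1).

By (1) and Montel's theorem, the functions $(\phi-\phi')/\|\phi-\phi'\|$ form a precompact family. This implies (2). Comparing the $x$-gradients at $(o,o)$ gives $|1-\sigma|\leq C\|\phi'-\sigma\phi\|$, which implies (3). The upper bounds in (4) follow from (1) and Cauchy's estimate. For the lower bound, put $\sigma=\rho_w(\phi')/\rho_w(\phi)$. Then $\rho_w(\phi')(\phi'_w-\phi_w)$ differs from $(\phi'-\sigma\phi)\circ S_w$ by a constant, and we apply (1) and (3).
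\end{proof}

\subsection{Absolute continuity}

For a past $\omega$ and $x\in U$, put $Y_u(x)=\log(h_\omega\circ S_u)'(x)\in\C/2\pi i\mathbb Z$. The next lemma is a weak estimate of Dolgopyat type.

\begin{lma}\label{osc}
Let $A\geq1$. If $\zeta\in\R+i\mathbb Z$ and $A^{-1}\leq|\zeta|\leq n^A$, then, uniformly in $\omega$ and $x$,
\[
\big|\E_{|u|=n}\exp\big(i\Re(\bar\zeta\,Y_u(x))\big)\big|\leq C_An^{-A}.
\]
\end{lma}

\begin{proof}
We first show that the expectation over words of length $L$ has modulus at most $1-c_A$ if $L\geq C_A\log(2+|\zeta|)$. Let $\varepsilon$ be small in terms of $A$. Consider words $u=l\,v\,y\,u'$, where $l\in\{0,1\}$, the word $v$ is minimal subject to $|\zeta||S_v'(o)|\leq\varepsilon$, and $y$ has a large fixed length. Put $\Xi_0=h'_{\omega0}/h'_{\omega1}$. Fix $v$ and $u'$, and let $y$ take two values $y_1,y_2$. With $x_r=S_{y_ru'}(x)$, the mixed difference of $Y_u(x)$ in $l$ and $y$ is $\log\Xi_0(S_vx_1)-\log\Xi_0(S_vx_2)$. This equals
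\[
(\log\Xi_0)'(S_vo)\,S_v'(o)\,\big(h_{0^\infty v}(x_1)-h_{0^\infty v}(x_2)+O(|S_v'(o)|)\big).
\]
By (\ref{poly}) and the Frostman bound for $\mu$, the first factor has modulus $\asymp1$ for a set of $v$ of probability at least $1/2$. By non-flatness and compactness, the sets $h_\omega(F)$ have width at least $c$ in every direction. So for these $v$ we can choose $y_1,y_2$ for which the mixed difference of $\Re(\bar\zeta Y_u)$ has modulus $\asymp\varepsilon$. The four corresponding terms then cancel by a definite proportion, which proves the claim.

Now let $L=\lceil C_A\log n\rceil$, with $C_A$ large. Write $u=v_1u_1v_2u_2\dots v_{k+1}$, where the blocks have length $L$, except that $v_{k+1}$ has length between $L$ and $3L$. Condition on the $v_r$. By the chain rule, $Y_u(x)$ is a constant plus
\[
\sum_{r=1}^k\log(h_{0^\infty v_r}\circ S_{u_r})'(S_{v_{r+1}}o)+O(n2^{-L}).
\]
The summands are independent, so the expectation is at most $(1-c_A)^k+O(n|\zeta|2^{-L})$.
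\end{proof}

Let $P_j$, $j\geq0$, be smooth Littlewood--Paley projections on $\R$, and let $\nu_\phi=\phi\m$ be the image of $\m$ under $\phi$.

\begin{prop}\label{ac}
For every cylinder $Q$ and $\phi\in\Theta$, the measure $\phi(\m|_Q)$ has a density $g_{\phi,Q}$, and $\phi\mapsto g_{\phi,Q}$ is continuous from $\Theta$ to $L^1(\R)$.
\end{prop}

\begin{proof}
Since $Q$ can be split into balanced cylinders, it is enough to show that $\|P_j\nu_\phi\|_1\leq Cj^{-2}$ for large $j$, uniformly in $\phi$. Let $k$ be the least integer with $2^{-(s-1/2)k}\leq j^{-2}$. For a random $w=(u,v)\in\mathcal W_{j-k}(\phi)$ put $\tilde\phi=2^{j-k}\rho_w\phi_w$. Its two coefficients lie in the annulus $\{a\leq|\lambda|\leq1\}$. By the triangle and Cauchy--Schwarz inequalities,
\[
\|P_j\nu_\phi\|_1\leq\E\|P_k(\tilde\phi\m)\|_1\leq C\big(\E\|P_k(\tilde\phi\m)\|_2^2\big)^{1/2}+C2^{-k}.
\]

Let $r=8^{-k}$ and write $u=u'u''$ with $|u''|=3k$. The word $u''$ determines the first limit geometry of $\tilde\phi$ up to $O(r)$. Given $u''$, the logarithm of the first coefficient is $Y_{u'}(S_{u''}o)$ plus a constant. We claim that, for every disc $B$ of radius $r$,
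\begin{equation}\label{renewal}
\sum_{n\asymp j}\mathbb P_{|u'|=n}\big(Y_{u'}(S_{u''}o)\in B\big)\leq Cr^2.
\end{equation}
To see this, majorise $1_B$ by a bump function with frequencies $|\zeta|\leq C/r$, and split it smoothly at $|\zeta|\asymp1/2$. Since $1/r$ is polynomial in $j$, Lemma \ref{osc} makes the high-frequency part negligible. The low-frequency part is $O(r^2(1+|\Re Y_{u'}-b|)^{-2})$, where $b$ is the real part of the centre of $B$. This sums to $O(r^2)$ along every infinite word, because the derivatives of its prefixes decay geometrically. The same estimate holds for $v$, which is independent of $u$.

The function $\tilde\phi\mapsto\|P_k(\tilde\phi\m)\|_2^2$ is $O(4^k)$-Lipschitz. By (\ref{renewal}) and Plancherel's theorem, its expectation is therefore at most
\[
C2^{-k}+C\sup_{\omega,\omega'}\int_{|\xi|\asymp2^k}\iint_{|\lambda|,|\lambda'|\leq1}\big|\widehat{h_\omega\mu}(\xi\lambda)\big|^2\big|\widehat{h_{\omega'}\mu}(\xi\lambda')\big|^2\,d\lambda\,d\lambda'\,d\xi,
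\]
where $d\lambda$ and $d\lambda'$ denote area. The Frostman bound makes each inner integral $O(2^{-sk})$. The total is $O(2^{(1-2s)k})$, as required.
\end{proof}

Write $g_\phi$ for the density of $\nu_\phi$, and $\m_{\phi,t}$ for the conditional measures of $\m$ on the level sets of $\phi$. Thus $\m_{\phi,t}(Q)=g_{\phi,Q}(t)/g_\phi(t)$.

\subsection{Slices are not flat}

\begin{lma}\label{surfaces}
For every $\phi\in\Theta$ and $\nu_\phi$-almost every $t$, the measure $\m_{\phi,t}$ vanishes on every $C^1$ submanifold of $\C^2$ of real dimension at most two.
\end{lma}

\begin{proof}
Say that $\phi$ \emph{spans} if there are cylinders $Q_1,\dots,Q_4$ such that no real $2$-plane meets all four sets $\mathbf h_\phi(Q_i)$, and $\prod_ig_{\phi,Q_i}$ is positive on a set of positive measure. This is an open condition by Proposition \ref{ac}, and $\phi$ spans if some $\phi_w$ does.

We first find one spanning configuration. Let $h=h_{0^\infty}$ and take non-collinear points $a_1,a_2,a_3\in h(F)$. The points
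\[
(a_1,a_1),\quad(a_2,a_1),\quad(a_1,a_2),\quad(a_3,a_3)
\]
are affinely independent. They lie in a hyperplane $\Re(\lambda_*X-\lambda_*Y)=0$ with $|\lambda_*|=1$. Let $\phi^*$ be the configuration with coefficients $(\lambda_*,-\lambda_*)$ and both pasts $0^\infty$. Let $w_1,\dots,w_4\in\mathcal W_n(\phi^*)$ index the cylinders whose images under $h\times h$ contain these points.

Keep the pasts fixed, and let the four real parameters $(\lambda,\lambda',t)$, $|\lambda|=1$, range over an $O(2^{-n})$-neighbourhood of $(\lambda_*,-\lambda_*,0)$. Rescale this neighbourhood by $2^n$ and let $n\to\infty$ along a subsequence. By affine independence, the map to $(t_{w_1},\dots,t_{w_4})$ converges to an invertible affine map. Each $\phi_{w_i}$ converges to a fixed configuration $\phi^{(i)}$. If the neighbourhood is large enough, Proposition \ref{ac} shows that the integral of $\prod_i\min\{1,g_{\phi_{w_i}}(t_{w_i})\}$ over the rescaled parameters tends to a positive multiple of $\prod_i\int\min\{1,g_{\phi^{(i)}}\}$. So some configuration $\phi^{**}$ near $\phi^*$, with both pasts $0^\infty$, spans.

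Next let $\phi$ be arbitrary and put $\sigma=S_0'(o)$. By Lemma \ref{osc} and Weyl's criterion, the numbers $(h_\omega\circ S_u)'(o)$ are dense in the torus $\C^*/\sigma^{\mathbb Z}$. Appending $0^n$ to $u$ multiplies this number by $\sigma^n$ and brings the past close to $0^\infty$. Hence, for every large $N$, there is $w$ such that $\rho_w\phi_w$ has pasts close to $0^\infty$ and coefficients relatively close to $\sigma^N$ times those of $\phi^{**}$. Choosing $N$ with $\arg\sigma^N$ small, we make $\phi_w$ as close as we like to $\phi^{**}$. Thus every configuration spans.

By compactness there is $c>0$ such that, for every $\phi$, the following holds for a set of $t$ of $\nu_\phi$-measure at least $c$:
\begin{equation}\label{span}
\text{$\mathbf h_\phi\m_{\phi,t}$ gives mass at most $1-c$ to the $c$-neighbourhood of any $2$-plane.}
\end{equation}
Let $z$ have law $\m$, let $t=\phi(z)$, and let $w\in\mathcal W_n(\phi)$ be such that $z\in Q_w$. Given $w$, the pair $(\phi_w,t_w)$ satisfies (\ref{span}) with probability at least $c$. By L\'evy's zero-one law, it almost surely does so for infinitely many $n$. Fix $t$ for which this holds $\m_{\phi,t}$-almost surely, and suppose that $\m_{\phi,t}(Z)>0$ for a submanifold $Z$ as in the statement. At a typical point of $Z$, the relative mass of $Z$ in $Q_w$ tends to $1$, while $\mathbf h_\phi(Z\cap Q_w)$ lies within $o(\rho_w)$ of a $2$-plane. This contradicts (\ref{span}).
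\end{proof}

For $R\geq1$, let $\mathcal F_R(\phi)$ be the set of functions $\Delta(x,y)=\Re(k(x)+k'(y))$ with $\operatorname{dist}(\Delta,\R\phi)\geq1/R$, where $k$ and $k'$ are holomorphic on $2U$, bounded by $R$, and vanish at $o$. Call an interval $I$ with $\nu_\phi(I)>0$ \emph{$(R,c)$-good for $\phi$} if
\[
\Big|\int_{\phi^{-1}(I)}e^{i\Delta}\,d\m\Big|\leq(1-c)\,\nu_\phi(I)\qquad\text{for all }\Delta\in\mathcal F_R(\phi).
\]

\begin{prop}\label{good}
Given $R\geq1$ and $\delta>0$, there are $c,r_0>0$ with the following property. For every $\phi\in\Theta$ and every partition of $\R$ into intervals of equal length $r\leq r_0$, the intervals which are not $(R,c)$-good have total $\nu_\phi$-measure at most $\delta$.
\end{prop}

\begin{proof}
Otherwise there are counterexamples with $\phi_n\to\phi$, $r_n\to0$ and $c_n\to0$. Let $I_n(t)$ be the interval of the $n$th partition containing $t$. By Proposition \ref{ac}, along a subsequence the normalised restrictions of $\m$ to $\phi_n^{-1}(I_n(t))$ converge weakly to $\m_{\phi,t}$ for $\nu_\phi$-almost every $t$. The same proposition shows that, for a set of $t$ of $\nu_\phi$-measure at least $\delta$, infinitely many $I_n(t)$ are not good. For almost every such $t$, Montel's theorem gives $\Delta\in\mathcal F_R(\phi)$ with $|\int e^{i\Delta}d\m_{\phi,t}|=1$. So $\Delta$ is constant on a set of positive $\m_{\phi,t}$-measure.

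In the coordinates $(X,Y)=\mathbf h_\phi$, the level set $\{\phi=t\}$ is $\{\Re X+\Re Y=t\}$. Suppose that $\Delta$ were constant on an open piece of it. Then $\Delta$ would be independent of $\operatorname{Im}X$ and $\operatorname{Im}Y$, hence linear in $\Re X$ and $\Re Y$, and hence a multiple of $\phi$. This is excluded. So each level set of $\Delta$ in $\{\phi=t\}$ is a proper analytic subset, and is covered by countably many submanifolds of dimension at most two. This contradicts Lemma \ref{surfaces}.
\end{proof}

\subsection{An estimate on trees}

The next lemma makes precise the statement that few configurations can be in phase. Consider a finite rooted tree whose leaves all have depth $M$, and a fully supported probability measure on the leaves. Write $\E_w^l$ for the conditional average over the descendants $w'$ lying $l$ generations below a node $w$.

Let $\mathcal X$ be a set. Suppose that each node $w$ carries a metric $d_w$ on $\mathcal X$ and a function $\tau_w:\mathcal X\to\R$. Call a set \emph{$w$-separated} if its points are at $d_w$-distance at least $1$ from one another. Assume that, for some constants $B_0,D_0,R_0\geq3$:
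\begin{enumerate}
\item[(T1)] $2d_{w'}\leq d_w\leq R_0d_{w'}$ when $w'$ is a child of $w$;
\item[(T2)] a $w$-separated set has at most $B_0$ points in any $d_w$-ball of radius $3$, and at most $D_0$ points in any $d_w$-ball of radius $R_0$;
\item[(T3)] $\tau_{w'}-\tau_w$ is $B_0$-Lipschitz for $d_w$ when $w'$ is a descendant of $w$.
\end{enumerate}
Given $c\in(0,1)$ and $L$, call $w$ \emph{mixing} if its depth is at most $M-L$ and
\[
\big|\E^L_w\,e^{i(\tau_{w'}(x)-\tau_{w'}(y))}\big|\leq1-c\qquad\text{whenever }1\leq d_w(x,y)\leq R_0+2.
\]
Given bounded Lipschitz functions $f_w:\mathcal X\to\C$ at the leaves, define $f_w$ at the other nodes by $f_w=\E^1_w\,e^{i(\tau_{w'}-\tau_w)}f_{w'}$. The same formula then holds with $\E^l_w$ in place of $\E_w^1$. Put $q=\lceil100c^{-1}L\log D_0\rceil$ and
\[
H_w(x)=\sup|f_w|+q^{-1}\Lip f_w,\qquad N_w=\sup_{\mathcal S}\sum_{x\in\mathcal S}H_w(x)^q.
\]
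Here the supremum and the Lipschitz constant in $H_w(x)$ are taken for $d_w$ on the closed unit ball about $x$, and $\mathcal S$ ranges over $w$-separated sets.

\begin{lma}\label{tree}
If $L$ is sufficiently large in terms of $B_0,D_0,R_0$ and $c$, then
\[
N_{\mathrm{root}}\leq(2B_0e^{B_0})^M\ \E\big[D_0^{\,b(w)}N_w\big],
\]
where the average is over the leaves $w$, and $b(w)$ is the number of proper ancestors of $w$ which are not mixing.
\end{lma}

\begin{proof}
By (T1) and (T3) we have $H_w\leq(1+B_0/q)\E^1_wH_{w'}$, and so
\begin{equation}\label{onestep}
H_w(x)^q\leq e^{B_0}\,\E_w^1H_{w'}(x)^q.
\end{equation}
By (T1), (T2) and greedy colouring, a $w$-separated set is a union of at most $D_0$ sets which are $w'$-separated, for any given child $w'$. Thus at every node which is not a leaf
\begin{equation}\label{anynode}
N_w\leq D_0e^{B_0}\,\E^1_wN_{w'}.
\end{equation}

Suppose that $w$ is mixing. Put $\Lambda(x)=(\E^L_wH_{w'}(x)^q)^{1/q}$. Call $x$ \emph{aligned} if $|f_w(y)|>(1-c/10)\Lambda(x)$ for some $y$ with $d_w(x,y)\leq1$. If $x$ is not aligned, then (T1) and (T3) give
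\[
H_w(x)\leq(1-c/10+B_0/q+2^{-L})\Lambda(x)\leq(1-c/20)\Lambda(x).
\]
So the non-aligned points of a $w$-separated set $\mathcal S$ contribute at most
\[
(1-c/20)^qD_0^L\,\E_w^LN_{w'}\leq\E_w^LN_{w'}.
\]

We claim that two aligned points $x,x'$ cannot satisfy $3\leq d_w(x,x')\leq R_0$. Suppose that they do. Assume that $\Lambda(x)\leq\Lambda(x')$, and let $y,y'$ be the corresponding witnesses. Then $1\leq d_w(y,y')\leq R_0+2$. For $w'$ lying $L$ generations below $w$, both $y$ and $y'$ belong to the $d_{w'}$-unit ball about $x$, and
\[
|f_{w'}(y)-f_{w'}(y')|\leq q2^{-L}(R_0+2)H_{w'}(x)\leq(c/10)H_{w'}(x).
\]
The vector $(f_{w'}(y))_{w'}$ has norm at most $\Lambda(x)$ in $L^2(\E^L_w)$. Its inner products with the unit vectors $(e^{-i\tau_{w'}(y)})_{w'}$ and $(e^{-i\tau_{w'}(y')})_{w'}$ both exceed $(1-c/5)\Lambda(x)$ in modulus. The inner product of these two unit vectors therefore has modulus at least $2(1-c/5)^2-1>1-c$. This contradicts mixing, and proves the claim.

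Let $w'$ be a child of $w$. Aligned points at $d_{w'}$-distance less than $1$ are at $d_w$-distance less than $R_0$, and hence less than $3$. By (T2), the aligned points of $\mathcal S$ form a union of at most $B_0$ sets which are $w'$-separated. With (\ref{onestep}) this gives
\begin{equation}\label{mixnode}
N_w\leq B_0e^{B_0}\,\E^1_wN_{w'}+\E_w^LN_{w'}.
\end{equation}
The lemma follows from (\ref{anynode}) and (\ref{mixnode}) by induction from the leaves.
\end{proof}

\subsection{A H\"older family of densities}

\begin{prop}\label{holder}
There are $\theta>0$ and $C_*\geq1$ such that, for arbitrarily large $K$, there is a $\theta$-H\"older function $g^*$ on $\Theta\times\R$ with the following properties.
\begin{enumerate}
\item[(1)] Each $g^*(\phi,\cdot)$ is a probability density supported in $[-C_0,C_0]$.
\item[(2)] If $g^*(\phi,t)>0$, then $g^*(\phi_w,t_w)\geq g^*(\phi,t)/C_*$ for some $w$ such that $\rho_w(\phi)\asymp2^{-K}$ and the second coefficient of $\phi_w$ has modulus in $[0.9a,1.1/a]$.
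\end{enumerate}
The H\"older constant may depend on $K$.
\end{prop}

\begin{proof}
\emph{Step 1: constants.} Put $\varepsilon=(2s-1)/3$. One generation of our trees will correspond to $K_0$ dyadic scales. We will verify (T1)--(T3) with $B_0$ depending only on the system, and with $D_0,R_0=2^{O(K_0)}$. Choose a large $K_0$, and then $\delta>0$, so that
\[
(2B_0e^{B_0})^{1/K_0}\leq2^{\varepsilon/2},\qquad D_0^{8\delta/K_0}\leq2^{\varepsilon/2}.
\]
Let $R$ be a large multiple of $R_0$, and let $2c$ and $r_0$ be given by Proposition \ref{good}. Choose $L$ large, which also makes the exponent $q$ of Lemma \ref{tree} as large as we wish. Finally, let $K$ be a large multiple of $K_0$. A constant $C$ or $C_q$ is independent of $K$, whereas $C_K$ may depend on all of these choices.

\medskip\noindent
\emph{Step 2: the measures.} Let $\{\phi_\alpha\}$ be a maximal $2^{-2K}$-separated subset of $\Theta$. Let $\{\chi_\alpha\}$ be a Lipschitz partition of unity subordinate to the balls $B(\phi_\alpha,2^{1-2K})$. These balls have bounded overlap.

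Fix $\alpha$. The empty pair and the sets $\mathcal W_n(\phi_\alpha)$, $n=K_0,2K_0,\dots,K$, form a tree. For a dyadic interval $I$ of length $2^{-K}$ with $\nu_{\phi_\alpha}(I)>0$, let $\m_I$ be the normalised restriction of $\m$ to $\phi_\alpha^{-1}(I)$. Call a node $w$ at scale $n$ \emph{$I$-good} if $n\leq K-LK_0$ and the interval $(I-\phi_\alpha(z_w))/\rho_w(\phi_\alpha)$ is $(R,2c)$-good for $(\phi_\alpha)_w$.

By Proposition \ref{ac} the densities $g_\phi$ are uniformly integrable. So there is $A_0$, independent of $K$, such that the intervals with $\nu_{\phi_\alpha}(I)>A_02^{-K}$ have total mass at most $1/4$. For a leaf $w$, we \emph{keep} the pair $(w,I)$ if $\nu_{\phi_\alpha}(I)\leq A_02^{-K}$ and at most $8\delta K/K_0$ proper ancestors of $w$ fail to be $I$-good.

Take $z$ with law $\m$, and the pair $(w,I)$ with $z\in Q_w\cap\phi_\alpha^{-1}(I)$. By Proposition \ref{good}, each ancestor of $w$ fails to be $I$-good with probability at most $\delta$, apart from a number of final generations which is bounded independently of $K$. By Markov's inequality, the probability $Z_\alpha$ that $(w,I)$ is kept is at least $1/2$. Define probability vectors by
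\[
p_w(\phi)=\sum_\alpha\frac{\chi_\alpha(\phi)}{Z_\alpha}\sum_{I:\,(w,I)\text{ kept for }\alpha}\nu_{\phi_\alpha}(I)\,\m_I(Q_w).
\]
Choosing pairs of words successively according to these vectors defines probability measures $\m^*_\phi$ on $F\times F$ such that
\begin{equation}\label{selfsim}
\m^*_\phi=\sum_wp_w(\phi)\,S_w\m^*_{\phi_w}.
\end{equation}
Put $\nu^*_\phi=\phi\m^*_\phi$. By construction,
\begin{equation}\label{slab}
\sum_{w:\,|t_w|\leq C_0+1}p_w(\phi)\leq C2^{-K}\qquad\text{for all }\phi\text{ and }t.
\end{equation}
For large $K$, iterating (\ref{slab}) gives $\nu^*_\phi(J)\leq C_K|J|^{3/4}$ for all intervals $J$.

Couple the choices of words for two configurations $\phi,\phi'$. By Lemma \ref{metric}(4), they first differ at any given step with probability at most $C_K\|\phi-\phi'\|$. Hence
\begin{equation}\label{coupling}
\Big|\int f\,d\m^*_\phi-\int f\,d\m^*_{\phi'}\Big|\leq C_K\|\phi-\phi'\|\sum_{n\geq0}\min\{\|f\|_\infty,2^{-n}\Lip f\}.
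\end{equation}

\medskip\noindent
\emph{Step 3: the quantity to be estimated.} Let $\eta>0$ be small in terms of $K$. Take a non-zero Schwartz function $\psi$ with $\hat\psi\geq0$ supported in $[1-\eta,1+\eta]$. For $\xi\geq1$ put
\[
G(\phi,t,\xi)=\int\psi\big(\xi(t-\phi(z))\big)\,d\m^*_\phi(z).
\]
By (\ref{selfsim}),
\begin{equation}\label{Grec}
G(\phi,t,\xi)=\sum_wp_w(\phi)\,G\big(\phi_w,t_w,\xi\rho_w(\phi)\big).
\end{equation}
The bound on $\nu_\phi^*(J)$ and (\ref{coupling}) give two crude estimates.
\begin{enumerate}
\item[(a)] $\partial_\xi G$ is $O_K(\xi^{-7/4})$, and is $O_K(\xi^{-3/4})$-Lipschitz in $(\phi,t)$. Indeed, $\xi\partial_\xi G$ has the same form as $G$, with $x\psi'(x)$ in place of $\psi(x)$.
\item[(b)] For $|t|\geq C_0+1$, both $G$ and its Lipschitz constant in $(\phi,t)$ are $O_K((\xi|t|)^{-10})$.
\end{enumerate}

Let $\Theta_j$ be a maximal $2^{-j}$-separated subset of $\Theta$. By Lemma \ref{metric}(2), $\#\Theta_j\leq C2^{Cj}$. For $\phi\in\Theta_j$ and $2^j\leq\xi<2^{j+1}$ put
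\[
\mathcal H(\phi,t,\xi)=\sup|G(\cdot,t,\xi)|+2^{-j}\Lip G(\cdot,t,\xi),
\]
both terms being taken on $B(\phi,2^{1-j})$. Define the finite numbers
\[
\mathcal N_j=\sum_{\phi\in\Theta_j}\int_{2^j}^{2^{j+1}}\!\!\int_\R\mathcal H(\phi,t,\xi)^q\,dt\,\frac{d\xi}\xi .
\]
We will prove that, for $j$ large in terms of $K$,
\begin{equation}\label{key}
\mathcal N_j\leq C_q\,2^{-(q+2s-\varepsilon)K}\max_{|j'-(j-K)|\leq C}\mathcal N_{j'}+C_K2^{-7qj/4+Cj}.
\end{equation}

\medskip\noindent
\emph{Step 4: one cluster of configurations.} Put $r_j=2^{(\kappa+2)K-j}$. Let $\phi_0$ range over a maximal $r_j$-separated subset of $\Theta$, and call $\mathcal X=B(\phi_0,2r_j)$ a cluster. Fix $\mathcal X$, $t$ and $\xi\in[2^j,2^{j+1})$.

Split (\ref{Grec}) according to $\alpha$ and $I$. Boundedly many $\chi_\alpha$ are non-zero on $\mathcal X$, and for these $\mathcal X\subset B(\phi_\alpha,2^{2-2K})$. For large $j$, the factor $\chi_\alpha$ at most doubles the norm defining $\mathcal H$. By (b), the intervals $I$ at distance more than $C2^{-K}$ from $t$ make a contribution that is covered by the last term of (\ref{key}). So fix one of the boundedly many remaining pairs $(\alpha,I)$.

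Use the tree of $\alpha$ with the measure $\m_I$, omitting nodes of measure zero. For $\phi,\phi'\in\mathcal X$ set
\[
\xi_w=\xi\rho_w(\phi_0),\qquad d_w(\phi,\phi')=\xi_w\|\phi_w-\phi'_w\|,\qquad\tau_w(\phi)=\xi_w\,t_w(\phi),
\]
where $t_w(\phi)=(t-\phi(z_w))/\rho_w(\phi)$. At a leaf $w$ put
\[
f_w(\phi)=e^{-i\tau_w(\phi)}\,G\big(\phi_w,t_w(\phi),\xi\rho_w(\phi)\big)
\]
if $(w,I)$ is kept, and $f_w=0$ otherwise. The part of (\ref{Grec}) under consideration is exactly $\chi_\alpha Z_\alpha^{-1}\nu_{\phi_\alpha}(I)\,e^{i\xi t}f_{\mathrm{root}}$.

Conditions (T1) and (T2) follow from Lemma \ref{metric}. For a descendant $w'=w\tilde w$ of $w$, direct substitution gives
\[
\tau_{w'}-\tau_w=-\xi_w\phi_w(z_{\tilde w})+\xi_w(\sigma-1)\big(t_w-\phi_w(z_{\tilde w})\big),\qquad \sigma=\frac{\rho_{\tilde w}((\phi_0)_w)}{\rho_{\tilde w}(\phi_w)}.
\]
By Lemma \ref{metric}(4), $|\sigma-1|\leq C_K/\xi$, and $\sigma$ is $C/\xi_w$-Lipschitz for $d_w$. The function $t_w-\phi_w(z_{\tilde w})$ is $C_K/\xi_w$-Lipschitz. It is also $O(\rho_{\tilde w})$, because $\m_I(Q_{w'})>0$. So the last term in the display is $(C\rho_{\tilde w}+C_K/\xi)$-Lipschitz. This proves (T3).

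Suppose that $w$ is $I$-good and $1\leq d_w(\phi,\phi')\leq R_0+2$. Put $\Delta=\xi_w(\phi_w-\phi'_w)$. The configurations $\phi_w$ and $\phi'_w$ are within $C2^{-2K}$ of $(\phi_\alpha)_w$, so Lemma \ref{metric}(1) and (3) give $\Delta\in\mathcal F_R((\phi_\alpha)_w)$. Let $w'=w\tilde w$ lie $L$ generations below $w$. For every $z\in Q_{\tilde w}$ we have
\[
(\tau_{w'}-\tau_w)(\phi)-(\tau_{w'}-\tau_w)(\phi')=-\Delta(z)+O\big(R2^{-LK_0}+C_K/\xi\big).
\]
The error is less than $c$ when $L$ and $j$ are large. Hence $I$-good nodes are mixing. Lemma \ref{tree} and the choices in Step 1 now give
\begin{equation}\label{rootbound}
N_{\mathrm{root}}\leq2^{\varepsilon K}\sum_{w\text{ leaf}}\m_I(Q_w)\,N_w.
\end{equation}

It remains to bound $N_w$ at a leaf. On $\mathcal X$, the frequency $\xi\rho_w(\phi)$ is within $C_K$ of $\xi_w$ and is $C_K$-Lipschitz for $d_w$. By (a), replacing it by $\xi_w$ in $f_w$ changes $H_w$ by $O_K(\xi^{-7/4})$. We are left with $\tilde G(\phi_w,t_w(\phi))$, where
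\[
\tilde G(\phi',t')=e^{-i\xi_wt'}G(\phi',t',\xi_w).
\]
As a function of $t'$, this has spectrum in $[-\eta\xi_w,\eta\xi_w]$, and so it is reproduced by convolution with a Schwartz kernel of width $1/(\eta\xi_w)$. On $\mathcal X$, the function $t_w(\phi)$ is within $C_K/\xi_w$ of $t_w(\phi_0)$ and is $C_K/\xi_w$-Lipschitz. Choose $\eta$ so that $\eta C_K\leq1$ for this constant, which does not depend on $\psi$. Let $2^{j'}\leq\xi_w<2^{j'+1}$, and let $\mathcal H^*(\phi',\cdot,\xi_w)$ be the convolution of $\mathcal H(\phi',\cdot,\xi_w)$ with $\eta\xi_w(1+\eta\xi_w|x|)^{-2}$. Applying the reproducing formula to $\tilde G$ and $\partial_{t'}\tilde G$, and using the doubling property, we obtain
\begin{equation}\label{leafbound}
N_w\leq C_q\sum_{\phi'}\mathcal H^*\big(\phi',t_w(\phi_0),\xi_w\big)^q+C_K\xi^{-7q/4}.
\end{equation}
The sum is over those $\phi'\in\Theta_{j'}$ which lie within $C2^{-j'}$ of $\{\phi_w:\phi\in\mathcal X\}$.

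\medskip\noindent
\emph{Step 5: summing over clusters.} By doubling, the contribution of $(\alpha,I)$ to the sum of $\mathcal H(\phi,t,\xi)^q$ over $\phi\in\Theta_j\cap B(\phi_0,r_j)$ is at most $C_q\nu_{\phi_\alpha}(I)^qN_{\mathrm{root}}$. For a kept pair,
\[
\nu_{\phi_\alpha}(I)^q\,\m_I(Q_w)\leq(A_02^{-K})^{q-1}\m(Q_w)\leq C_q2^{-(q-1+2s)K}.
\]
Insert (\ref{rootbound}) and (\ref{leafbound}), and integrate in $t$ and $\xi$. The substitution $t\mapsto t_w(\phi_0)$ gives a further factor $\rho_w(\phi_0)\asymp2^{-K}$. The substitution $\xi\mapsto\xi_w$ preserves $d\xi/\xi$. Young's inequality lets us replace $\mathcal H^*$ by $\mathcal H$. Therefore (\ref{key}) follows once we know that each $\phi'\in\Theta_{j'}$ occurs for a number of quadruples $(\phi_0,\alpha,I,w)$ which is bounded independently of $K$.

Here we use faithfulness. If $\phi'$ occurs, then it is within $C2^{-j'}$ of $\phi_w$ for some $\phi$ in the cluster. The pasts of $\phi_w$ end with the two words of $w$, whose lengths are $O(K)$. For large $j$, these words must therefore be suffixes of the two pasts of $\phi'$. Their derivatives are $\asymp2^{-K}$, so there are boundedly many possibilities for $w$. Given $w$, Lemma \ref{metric}(4) confines $\phi$ to a set of diameter $C2^{\kappa K-j'}\leq r_j$, and this meets boundedly many clusters. Finally there are boundedly many $\alpha$ for each cluster, and boundedly many $I$ for each $\alpha$ and $w$. This proves (\ref{key}).

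\medskip\noindent
\emph{Step 6: conclusion.} We have $2s-\varepsilon=1+2\varepsilon$. Taking $q$ and then $K$ large, induction on $j$ in (\ref{key}) gives
\[
\mathcal N_j\leq C_K2^{-(q+1+\varepsilon)j}.
\]
The integral $\int\hat\psi(\zeta/\xi)\,d\xi/\xi$ is a positive constant for $\zeta>0$. So for large $j$ the positive-frequency part of $P_j\nu^*_\phi$ is obtained by applying a smooth frequency cutoff to a constant multiple of $\int_{\xi\asymp2^j}G(\phi,\cdot,\xi)\,d\xi$. The negative-frequency part is its conjugate. Hence $\|P_j\nu^*_\phi\|_q\leq C_K2^{-(1+\varepsilon)j/q}$, and Bernstein's inequality gives
\[
\|P_j\nu^*_\phi\|_\infty\leq C_K2^{-\varepsilon j/q}.
\]
By (\ref{coupling}), $P_j\nu^*_\phi(t)$ is $C_K4^j$-Lipschitz in $(\phi,t)$. Thus $\nu^*_\phi$ has a density $g^*(\phi,\cdot)$ which is jointly H\"older with exponent $\theta=\varepsilon/(3q)$. This exponent is independent of $K$.

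Property (1) is clear. By (\ref{selfsim}),
\[
g^*(\phi,t)=\sum_wp_w(\phi)\rho_w(\phi)^{-1}g^*(\phi_w,t_w).
\]
By (\ref{slab}), the coefficients of the non-zero terms add up to at most a constant $C_*$ independent of $K$. This gives (2).
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{secmain}

Take $K$ in Proposition \ref{holder} so large that the pairs $w$ in (2) satisfy $(2\rho_w)^\theta\leq1/(2C_*)$.

Use $h=h_{0^\infty}$ as a coordinate in each variable. The linear part of $\Psi$ at a point $z$ is then $\ell_z=\Re(\beta(z)h(x)+\beta'(z)h(y))$. Near the given point of $F\times F$, the coefficients $\beta$ and $\beta'$ are Lipschitz and bounded away from zero. For a small cylinder $Q_w$ there, define $r_w>0$ and $\phi^w$ by
\[
\ell_{z_w}\circ S_w=\ell_{z_w}(z_w)+r_w\phi^w,
\]
where the first coefficient of $\phi^w$ has modulus one. We can choose $w_0$ with $Q_{w_0}\subset W$, with $\phi^{w_0}\in\Theta$, and with $r_{w_0}$ as small as we like.

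By Proposition \ref{holder}(1) there is an interval $J$ on which $g^*(\phi^{w_0},\cdot)\geq c_0:=1/(4C_0)$. Let $t_*\in\Psi(z_{w_0})+r_{w_0}J$, and write $t^w=(t_*-\Psi(z_w))/r_w$. We construct successive extensions $w_n$ of $w_0$ such that $\phi^{w_n}\in\Theta$ and
\begin{equation}\label{path}
g^*(\phi^{w_n},t^{w_n})\geq c_0(2C_*)^{-n},\qquad r_{w_n}^\theta\leq r_{w_0}^\theta(2C_*)^{-n}.
\end{equation}

Given $w=w_n$, let $\tilde w$ be provided by Proposition \ref{holder}(2) for the pair $(\phi^w,t^w)$, and put $w_{n+1}=w\tilde w$. By Taylor's theorem, $(\phi^{w_{n+1}},t^{w_{n+1}})$ is within $C_{K,\Psi}\,r_w$ of $((\phi^w)_{\tilde w},(t^w)_{\tilde w})$, and $r_{w_{n+1}}\leq2\rho_{\tilde w}r_w$. In particular $\phi^{w_{n+1}}\in\Theta$, and
\[
g^*(\phi^{w_{n+1}},t^{w_{n+1}})\geq C_*^{-1}c_0(2C_*)^{-n}-C_{K,\Psi}\,r_{w_0}^\theta(2C_*)^{-n}.
\]
This gives (\ref{path}) for $n+1$, provided that $r_{w_0}$ was chosen small enough.

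By (\ref{path}) we have $|t^{w_n}|\leq C_0$, so $\Psi(z_{w_n})\to t_*$. The points $z_{w_n}$ converge to a point of $Q_{w_0}$. Hence $\Psi(Q_{w_0})$ contains the interval $\Psi(z_{w_0})+r_{w_0}J$. For the last assertion of the theorem, take $\Psi(x,y)=|x-y|$ near a pair of distinct points of $F$. \qed

\subsection{Proofs of Proposition \ref{within} and Theorem \ref{distance}}\label{secappl}

We treat the Julia set $X$ of a rational map $f$ first, and use two known results. The hyperbolic dimension is the supremum of the dimensions of the attractors of finite systems of inverse branches of iterates of $f$ which map a disc compactly into itself with disjoint images; see \cite{Rempe}. If a non-empty relatively open subset of $X$ lies in a smooth curve, then $X$ lies in a circle \cite{BE}.

\medskip\noindent
\emph{Construction of the system.} Take such a system of inverse branches whose attractor has dimension greater than $s$. Choose a small disc in $\C$ centred on the attractor, and normalise it to be $U$. Fix a word $v$ which maps the original disc into $\frac12U$. The compositions $S_{vu}$ with $|u|=k$ are inverse branches of $O(k)$ different iterates of $f$, while $\sum_{|u|=k}\inf|S_u'|^s$ grows exponentially. For large $k$, those belonging to one suitable iterate form a conformal system of dimension greater than $s$. Replace $f$ by this iterate.

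By (\ref{renorm}), if some $h_\omega(F)$ lies in a line, then so does each $h_{\omega0^n}(F)$, and hence so does $h_{0^\infty}(F)$. Suppose that this happens. By \cite{BE} there is a point $z\in X\cap\frac12U$ whose image under $h_{0^\infty}$ is off that line. Take a point of $F$ outside the countable postcritical set. Its preimages accumulate at $z$. Composing a local inverse branch at this point with a suitable $S_u$, we obtain an inverse branch of some $f^n$ which maps $3U$ into an arbitrarily small neighbourhood of $z$. Add it to the $n$th iterate of the system. Distinct branches of $f^{-n}$ have disjoint images, so the result is a conformal system. The map $h_{0^\infty}$ is unchanged, and so the new system is non-flat. Again we may assume that all of its maps are branches of $f^{-1}$.

\medskip\noindent
\emph{Faithfulness.} We use the parametrisations of leaves familiar from \cite{LM}. Given $\omega$, put
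\[
\psi_0=h_\omega^{-1},\qquad\psi_n=S_{\omega_{-n}\dots\omega_{-1}}\circ\psi_0
\]
near $0$. Then $f\circ\psi_{n+1}=\psi_n$. By (\ref{renorm}), $\psi_n$ is the inverse of another limit geometry precomposed with a strongly contracting affine map. Koebe's theorem shows that it extends univalently to a disc about $0$ of radius at least $2^n/C$. Consequently every $\psi_n$ extends to a meromorphic function on $\C$.

Suppose that $h_\omega=h_{\tilde\omega}$, and define $\tilde\psi_n$ from $\tilde\omega$ in the same way, so that $\tilde\psi_0=\psi_0$. Since $f$ is not postcritically finite, it has a critical point $p$ with infinite forward orbit. Choose $b$ so large that $f^j(p)$ is not critical for $j\geq b$, and so that each critical point $p'$ whose forward orbit meets that of $p$ satisfies $f^{b+e}(p')=f^b(p)$ for some integer $e=e(p')\geq-b$.

Fix $n>b$. The set $f^{-j}(p)$ has at least three points for large $j$. Applying Picard's theorem to $\psi_{n+j}$, we find $z\in\C$ with $\psi_n(z)=p$. Then $z$ is a critical point of $\psi_0$. For large $N$ the map $\tilde\psi_N$ is univalent near $z$, so $p'=\tilde\psi_{n'}(z)$ is a critical point of $f$ for some $n'\geq1$. We have $f^{n'}(p')=\psi_0(z)=f^n(p)$. Since the orbit of $p$ is infinite, this forces $n'=n+e(p')$. Therefore
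\[
\tilde\psi_{n-b}(z)=f^{b+e}(p')=f^b(p)=\psi_{n-b}(z).
\]
The map $f^{n-b}$ is injective near $f^b(p)$, and its compositions with $\psi_{n-b}$ and $\tilde\psi_{n-b}$ are both $\psi_0$. So $\psi_{n-b}=\tilde\psi_{n-b}$ near $z$, and hence everywhere. Evaluating near $0$ shows that $\omega$ and $\tilde\omega$ share their last $n-b$ letters. Since $n$ was arbitrary, $\omega=\tilde\omega$.

\medskip\noindent
\emph{Schottky groups.} Carry out the same construction with reduced words in the generators in place of inverse branches. We use words of a common even length which can be concatenated without cancellation; the initial system comes from the Markov coding as in \cite[Proposition 2.5]{FP}. Now each $h_\omega$ is a M\"obius map. A relatively open piece of the limit set cannot lie in a circle, since its images under the group would force the whole limit set to do so. We can therefore add one word to make the system non-flat, as before. The pole of $h_\omega$ is
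\[
\lim_{n\to\infty}S_{\omega_{-1}}^{-1}\circ\dots\circ S_{\omega_{-n}}^{-1}(\infty),
\]
which is the limit point coded by the reduced word $\omega_{-1}^{-1}\omega_{-2}^{-1}\cdots$. Different pasts give different reduced words, and so different poles. Hence the system is faithful. This proves Proposition \ref{within}. \qed

\medskip
Theorem \ref{distance} now follows from Proposition \ref{within} and Theorem \ref{main}, unless $X$ is the Julia set of a postcritically finite map. Such a Julia set is well known to be connected. So $X\cap\C$ contains a non-degenerate continuum, whose distance set contains an interval. \qed

\end{document}
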